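\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate]{itemsep=1pt, topsep=2pt, label=(\arabic*)}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ed}{\mathrm{ed}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Rad}{\mathrm{Rad}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mI}{\mathcal{I}}

\theoremstyle{plain}
\newtheorem{sectheorem}{Theorem}[section]
\newtheorem{secproposition}[sectheorem]{Proposition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
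\newtheorem{secremark}[sectheorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title{\large\textbf{Incompressibility of Finite \'Etale Covers of Moduli Spaces of Curves}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that for $g\geq 3$ every nontrivial connected finite \'etale cover of the moduli stack $\mM_g$ of complex curves has essential dimension $3g-3$. This was known for congruence covers, by Farb, Kisin, and Wolfson, and for certain quantum covers, by Brosnan and Fakhruddin. For a cover of $\mM_{g,n}$ with simple monodromy group, we show that the essential dimension is $3g-3+k$, where $k$ is the number of marked points on which the cover depends. In genus $2$, the only compressible covers are the cyclic ones. The proof combines the fixed point method with an independence theorem for Dehn twists in arbitrary finite quotients of mapping class groups.
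\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

We work over $\C$. Let $K\supset\C$ be a field and $E$ a finite \'etale $K$-algebra. An intermediate field $\C\subset K_0\subset K$ is a \emph{field of definition} of $E$ if $E\cong E_0\otimes_{K_0}K$ for some \'etale $K_0$-algebra $E_0$. The \emph{essential dimension} of $E$, and its \emph{essential $p$-dimension} at a prime $p$, are
\[
\ed(E/K)=\min_{K_0}\ \mathrm{tr.deg}_\C K_0,
\qquad
\ed(E/K;p)=\min_{K'}\ \ed(E\otimes_KK'/K').
\]
Here $K_0$ runs over the fields of definition and $K'$ over the finite extensions of $K$ of degree prime to $p$.

For a finite surjective morphism $X\to Y$ of irreducible varieties, we apply these definitions to $\C(X)/\C(Y)$. Thus $\ed(X\to Y)$ is the least dimension of a variety from which the cover can be pulled back by a rational map. We have
\[
\ed(X\to Y;p)\leq \ed(X\to Y)\leq\dim Y.
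\]
The cover is \emph{incompressible} if the second inequality is an equality, and \emph{$p$-incompressible} if both are.

These invariants were introduced by Buhler and Reichstein \cite{BR97} and by Reichstein and Youssin \cite{RY00}. They formalize a question of Kronecker and Klein: how many variables does an algebraic function need after a rational substitution? We refer to \cite{FKW21} for the history. In this paper we answer the question for all algebraic functions of a curve that are unramified on the moduli stack.

Let $\Sigma=\Sigma_{g,n}$ be a closed oriented surface of genus $g$ with marked points $x_1,\dots,x_n$, and let $\Mod_{g,n}$ be its pure mapping class group. We drop the index $n$ when it is zero. The group $\Mod_{g,n}$ acts on Teichm\"uller space $\mT_{g,n}$. The orbifold quotient is the moduli stack $\mM_{g,n}$, and the ordinary quotient is the coarse moduli space $M_{g,n}$, of dimension $3g-3+n$. Connected finite \'etale covers of $\mM_{g,n}$ correspond to conjugacy classes of subgroups $\Gamma\subset\Mod_{g,n}$ of finite index. Each $\Gamma$ gives a finite morphism of normal varieties
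\[
M_\Gamma=\Gamma\backslash\mT_{g,n}\longrightarrow M_{g,n}.
\]
We consider either $g\geq3$ or $(g,n)=(2,0)$. In the second case the hyperelliptic involution acts trivially on $\mT_2$, and we always assume that it belongs to $\Gamma$. The degree of the cover is then the index of $\Gamma$.

Farb, Kisin, and Wolfson proved by arithmetic methods that the congruence cover $M_g[N]\to M_g$, which trivializes the $N$-torsion of the Jacobian, is $p$-incompressible for $p\mid N$ \cite[Corollary 4]{FKW21}. Brosnan and Fakhruddin \cite[Section 4]{BF24} gave a second proof, using the local monodromy at a totally degenerate stable curve. By the same ``fixed point method'' they proved incompressibility for certain covers arising from topological quantum field theory. In each case the argument uses an explicit description of the cover.

For principally polarized abelian varieties of dimension at least two, every finite \'etale cover of the moduli stack is dominated by a congruence cover. The situation for curves is very different. The finite quotients of $\Mod_g$ have not been classified. They include groups of Lie type of unbounded rank \cite{MR12,Fun13} and, for large $g$, alternating groups \cite{DT06}. The results above therefore leave open whether $\mM_g$ has any nontrivial compressible \'etale cover. We show that for $g\geq3$ it has none.

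For example, consider the algebraic function that assigns to a general curve one of its connected unramified $A_5$-covers. For large $g$, each irreducible component of this function has alternating monodromy, so it has no congruence cover as a quotient. Our theorem shows that each component needs $3g-3$ variables. See Subsection~\ref{subsec:ex1}.

To state the main theorem, we attach the following data to $\Gamma$.
\begin{itemize}
\item The \emph{monodromy group} $G$ is the image of $\Mod_{g,n}$ in the permutation group of $\Mod_{g,n}/\Gamma$. We write $\rho\colon\Mod_{g,n}\to G$ for the projection.
\item A marked point is \emph{active} if $\rho$ does not factor through the homomorphism $\Mod_{g,n}\to\Mod_{g,n-1}$ that forgets it. Let $k$ be the number of active points.
\item Let $\Rad(G)$ be the largest solvable normal subgroup of $G$. Dehn twists about nonseparating curves are conjugate, and we let $m$ be their common order in $G/\Rad(G)$.
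\end{itemize}
We call a finite group \emph{monolithic} if it has a unique minimal normal subgroup and this subgroup is nonabelian. Nonabelian simple groups are monolithic.

\begin{sectheorem}\label{thm:main}
Let $\Gamma\subsetneq\Mod_{g,n}$ be a subgroup of finite index, and define $G$, $k$, and $m$ as above.
\begin{enumerate}
\item Suppose $g\geq3$. Then $m>1$, and for every prime $p\mid m$,
\[
3g-3\leq\ed(M_\Gamma\to M_{g,n};p)\leq\ed(M_\Gamma\to M_{g,n})\leq3g-3+k.
\]
In particular, if $n=0$, then $M_\Gamma\to M_g$ is $p$-incompressible for every $p\mid m$, and hence incompressible.
\item Suppose $g\geq3$ and $G$ is monolithic. Then for every prime $p\mid m$,
\[
\ed(M_\Gamma\to M_{g,n};p)=\ed(M_\Gamma\to M_{g,n})=3g-3+k.
\]
\item Suppose $(g,n)=(2,0)$. If $G$ is cyclic, then $\ed(M_\Gamma\to M_2)=1$. Otherwise $M_\Gamma\to M_2$ is $p$-incompressible for some prime $p$.
\end{enumerate}
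\end{sectheorem}

\begin{secremark}
Since $\Mod_{g,n}$ is perfect for $g\geq 3$, part (2) applies whenever $G$ is simple. It says that no compression does better than forgetting the inactive points. This fails for general $G$; see Subsection~\ref{subsec:ex3}.
\end{secremark}

\begin{secremark}
The passage from commuting Dehn twists to essential dimension is due to Brosnan and Fakhruddin \cite{BF24}. The new ingredient is Proposition~\ref{prop:independence}. It implies that every nontrivial finite quotient of $\Mod_g$, $g\geq3$, contains $(\Z/p\Z)^{3g-3}$ for some prime $p$. The closest earlier results of this kind that we know are those of Kielak and Pierro \cite{KP20}, who used rank bounds of size $g$ to determine the smallest nontrivial quotient of $\Mod_g$. As in their work, we turn a relation among disjoint twists into an unexpected commutation relation. For $3g-3$ twists the resulting relation does hold in the symplectic quotients. Our main task is to show that it holds in no other monolithic quotient.
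\end{secremark}

\begin{secremark}
The analogous statement for the cover $M_{0,n}\to M_{0,n}/S_n$, $n\geq5$, would say that the essential dimension of $S_n$ is $n-3$. We prove nothing about this case. Our argument uses pants decompositions made of nonseparating curves.
\end{secremark}

The paper is organized as follows. Section~\ref{sec:ed} proves a standard lower bound for essential dimension in the form that we need, and Section~\ref{sec:fixed} applies it at the boundary of the moduli space. Section~\ref{sec:basics} collects known facts on mapping class groups. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, after several lemmas on centralizers of powers of Dehn twists. Section~\ref{sec:examples} contains examples.

\section{Essential dimension}\label{sec:ed}

For a finite abelian group $A$, put $\rank_pA=\dim_{\F_p}A/pA$. This number does not increase on passing to a subgroup or a quotient. We write $\Gal_K$ for the absolute Galois group of a field $K$. An \'etale $K$-algebra of degree $d$ corresponds to a homomorphism $\Gal_K\to S_d$, defined up to conjugacy.

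We use one fact from ramification theory \cite[Chapter 5]{EP05}. Suppose $F\supset\C$ is henselian for a valuation that is trivial on $\C$, has residue field $\C$, and has a free abelian value group of finite rank $r$. Then $\Gal_F\cong\widehat{\Z}^r$. This applies with $r=N$ to
\[
F_N=\C((t_1))\cdots((t_N)).
\]

The next proposition is a valuation-theoretic form of the lower bound of Reichstein and Youssin \cite{RY00}. We include the short proof.

\begin{secproposition}\label{prop:valuation}
Let $\C\subset K\subset F_N$ be a field and $E$ an \'etale $K$-algebra of degree $d$. Let $A\subset S_d$ be the image of the homomorphism $\Gal_{F_N}\to S_d$ attached to $E\otimes_KF_N$. Then $\ed(E/K;p)\geq\rank_pA$ for every prime $p$.
\end{secproposition}

\begin{proof}
Let $K'/K$ be finite of degree prime to $p$, and let $K_0\subset K'$ be a field of definition of $E\otimes_KK'$. The algebra $K'\otimes_KF_N$ is a product of fields, and one factor $F'$ has degree prime to $p$ over $F_N$. The image $A'\subset A$ of $\Gal_{F'}$ has index prime to $p$, so $\rank_pA'=\rank_pA$.

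The field $F'$ is henselian with residue field $\C$ and value group isomorphic to $\Z^N$. The restriction of its valuation to $K_0$ has residue field $\C$ and a free abelian value group, say of rank $r$. Elements with $\Z$-independent values are algebraically independent over $\C$, so $r\leq\mathrm{tr.deg}_\C K_0$.

The henselization $K_0^h$ embeds in $F'$ over $K_0$, and it has the same residue field and value group as $K_0$. Hence $\Gal_{F'}\to S_d$ factors through $\Gal_{K_0^h}\cong\widehat\Z^r$. So $A'$ lies in a finite abelian group generated by $r$ elements, and $\rank_pA'\leq r$.
\end{proof}

\section{The fixed point method}\label{sec:fixed}

Write $T_a$ for the Dehn twist about a curve $a$. Let $P=\{a_1,\dots,a_N\}$ be a pants decomposition of $\Sigma_{g,n}$, where $N=3g-3+n$ and marked points count as punctures. The twists $T_{a_i}$ commute, so
\[
A_P=\langle\rho(T_{a_1}),\dots,\rho(T_{a_N})\rangle\subset G
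\]
is abelian. The following criterion is the one used in \cite[Section 4]{BF24}. We give a proof that allows $\Gamma$ to have torsion and not to be normal.

\begin{sectheorem}\label{thm:fixed}
For every pants decomposition $P$ and every prime $p$,
\[
\ed(M_\Gamma\to M_{g,n};p)\geq\rank_pA_P.
\]
\end{sectheorem}

\begin{proof}
Pinching the curves of $P$ gives a stable pointed curve with $N$ nodes. We recall the local structure of the moduli space at this curve; see \cite[Chapters X--XII]{ACG11}. The base of its Kuranishi family is a polydisc $B$ with coordinates $t_1,\dots,t_N$, and the fibers are smooth exactly over $B^\circ=\{t_1\cdots t_N\neq0\}$. The moduli map $B\to\overline M_{g,n}$ is open. The monodromy $\pi_1(B^\circ)=\Z^N\to\Mod_{g,n}$ sends the standard generators to the twists $T_{a_i}$.

Put $K=\C(M_{g,n})$ and $E=\C(M_\Gamma)$. Pullback embeds $K$ in the field of meromorphic germs at $0\in B$, and hence in $F_N$. The cover of $\mM_{g,n}$ pulls back to the covering of $B^\circ$ attached to the $\Z^N$-set $\Mod_{g,n}/\Gamma$. This covering becomes trivial after the substitution $t_i=s_i^e$, where $e=|G|$.

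Choose a primitive element of $E/K$ and restrict it to the sheets of the trivial covering. The resulting functions are the distinct roots of its minimal polynomial. By the Riemann extension theorem they are meromorphic at $s=0$, so they lie in $F_N(s_1,\dots,s_N)$. The Galois group $(\Z/e\Z)^N$ of this field over $F_N$ permutes them as it permutes the sheets. Thus the image of $\Gal_{F_N}$ is $A_P$, and Proposition~\ref{prop:valuation} applies.
\end{proof}

\begin{secremark}
The proof gives an $A_P$-invariant valuation with residue field $\C$ on the Galois closure of $E/K$. Its center on any projective $G$-equivariant model is a point fixed by $A_P$. This explains the name of the method.
\end{secremark}

\section{Basics on mapping class groups}\label{sec:basics}

This section is expository. Our main reference is \cite{FM12}.

\subsection{Dehn twists and point-pushing}\label{subsec:twists}

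A \emph{surface} $S$ is compact, connected, and oriented, with finitely many marked points in its interior. We write $S^\circ$ for the complement of the marked points. The group $\Mod(S)$ consists of the isotopy classes of orientation-preserving homeomorphisms that fix the boundary and the marked points pointwise. A \emph{curve} is a simple closed curve in $S^\circ$, usually taken up to isotopy. We often use the \emph{change of coordinates principle} \cite[Section 1.3]{FM12}: two configurations of curves and arcs differ by a mapping class if the cut surfaces are homeomorphic compatibly with the gluing.

We have $fT_af^{-1}=T_{f(a)}$. Twists about disjoint curves commute, and twists about curves meeting once satisfy the braid relation. For $g\geq1$ the group $\Mod_{g,n}$ is generated by the twists about nonseparating curves, which form one conjugacy class. It is perfect for $g\geq3$. See \cite[Chapters 3--5]{FM12}.

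For a nonseparating curve $a\subset\Sigma$, let $D_a\subset\Mod_{g,n}$ be the subgroup that preserves $a$ and each of its two orientations. It is the image of the mapping class group of the surface obtained by cutting $\Sigma$ along $a$ \cite[Section 3.6]{FM12}.

Let $g\geq2$ and let $x$ be a marked point. Put $\pi_x=\pi_1(\Sigma^\circ\cup\{x\},x)$, with paths composed from left to right. Pushing $x$ along loops gives the Birman exact sequence \cite[Theorem 4.6]{FM12}
\[
1\longrightarrow\pi_x\longrightarrow\Mod_{g,n}\longrightarrow\Mod_{g,n-1}\longrightarrow1.
\]
We regard $\pi_x$ as a normal subgroup of $\Mod_{g,n}$, in such a way that $f\gamma f^{-1}=f_*(\gamma)$. A loop in a subsurface gives a mapping class supported in that subsurface. The point $x$ is active if and only if $\rho(\pi_x)\neq1$. Forgetting one marked point maps the group $\pi_y$ of any other marked point $y$ onto the corresponding subgroup of $\Mod_{g,n-1}$.

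\begin{lemma}\label{lem:loops}
Let $S$ be a surface of positive genus with one boundary component, and let $q\in\partial S$. Consider the nonseparating simple loops in $S^\circ$ that are based at $q$ and otherwise lie in the interior. They generate $\pi_1(S^\circ,q)$, and up to inversion they form one orbit under $\Mod(S)$.
\end{lemma}

\begin{proof}
The standard generators coming from the handles are loops of this kind. Sliding one of them successively across the marked points gives further such loops, and the quotients of consecutive ones are the remaining standard generators. The second assertion is the change of coordinates principle.
\end{proof}

\subsection{The action on homology}

Let $n=0$. The action of $\Mod_g$ on $H_1(\Sigma,\Z)$ is a surjection onto $\Sp_{2g}(\Z)$, under which a nonseparating twist maps to a transvection \cite[Chapter 6]{FM12}. Its kernel is the Torelli group $\mI_g$. We need the following two theorems.

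\begin{theorem}[{Putman \cite[Theorem 1.9]{Put08}; see also \cite[Theorem 2]{HM12}}]\label{thm:putman}
Let $g\geq3$ and let $v\in H_1(\Sigma_g,\Z)$ be primitive. Any two oriented curves representing $v$ are joined by a finite sequence of oriented curves representing $v$ in which consecutive terms are disjoint.
\end{theorem}

\begin{theorem}[\cite{Men65,BMS67}]\label{thm:csp}
For $g\geq2$, every homomorphism from $\Sp_{2g}(\Z)$ to a finite group factors through the surjection $\Sp_{2g}(\Z)\to\Sp_{2g}(\Z/e\Z)$ for some $e\geq1$.
\end{theorem}

\begin{corollary}\label{cor:sp}
For $g\geq3$, every monolithic quotient of $\Sp_{2g}(\Z)$ is the standard quotient $\PSp_{2g}(\F_\ell)$ for some prime $\ell$.
\end{corollary}

\begin{proof}
The kernel of the surjection $\Sp_{2g}(\Z/e\Z)\to\prod_{\ell\mid e}\PSp_{2g}(\F_\ell)$ is solvable, so it dies in every monolithic quotient. The factors of the product are nonabelian simple groups. A quotient of the product is therefore a subproduct, and a monolithic subproduct has one factor.
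\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

By Theorem~\ref{thm:fixed}, we must find a pants decomposition whose twists remain independent in $G$. A relation among them forces a power of one twist $T_a$ to commute in $G$ with a mapping class that moves $a$. In Subsections~\ref{subsec:Ha} and~\ref{subsec:annulus} we show that this power then commutes with a large normal subgroup. We assume $g\geq3$ until the proof of part (3).

\subsection{A generation lemma}

\begin{lemma}\label{lem:generation}
Let $a$ be a curve that separates a surface $S$ into two surfaces $S_1$ and $S_2$ of positive genus. Let $b$ be a curve that crosses $a$ transversally in exactly two points, such that the arc $b_i=b\cap S_i$ does not separate $S_i$ for $i=1,2$. Then $\Mod(S)$ is generated by $T_b$ and the images of $\Mod(S_1)$ and $\Mod(S_2)$.
\end{lemma}

\begin{proof}
Let $H$ be the subgroup generated by these elements. Capping a boundary component of $S$ with a once-marked disc gives a surjection of mapping class groups, for $S$ and for the $S_i$ containing that component. Its kernel is generated by the boundary twist \cite[Proposition 3.19]{FM12}, which lies in $H$. So we may assume that $S$ is closed. We use induction on the number of marked points.

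Suppose there are none. Then $\Mod(S)$ is generated by Lickorish's twists \cite[Section 4.4]{FM12}. Their curves consist of two in each handle and one joining each pair of consecutive handles. The standard separating curve between two consecutive handles meets only the joining curve, and it does so in the way described in the statement. By change of coordinates we may take these two curves to be $a$ and $b$. Hence $H=\Mod(S)$.

Now let $y$ be a marked point, say in $S_1$. By induction and the Birman exact sequence, it suffices to show that $W=H\cap\pi_y$ equals $\pi_y$. All paths below avoid the other marked points. The group $W$ is normalized by $H$ and contains every loop in $S_1$.

Since $b_1$ does not separate $S_1$, there is a loop $\gamma$ at $y$ in $S_1$ that crosses $b$ exactly once. Let $\gamma'$ be its initial segment up to the crossing. Then
\[
(T_b)_*(\gamma)\,\gamma^{-1}=\gamma'\,b^{\pm1}\,\gamma'^{-1}\in W.
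\]
So $W$ contains a loop $u\,b_2\,u'$, where $u$ and $u'$ are paths in $S_1$. Multiplying on both sides by loops in $S_1$, we see that it contains every loop of this form.

Fix $q\in a$ and a path $u$ in $S_1$ from $y$ to $q$. Slide the ends of $b_2$ along $a$ to $q$, so as to obtain a nonseparating simple loop $\delta$ in $S_2$. Then $u\delta u^{-1}\in W$. Applying $\Mod(S_2)$ and Lemma~\ref{lem:loops}, we get $u\,\pi_1(S_2^\circ,q)\,u^{-1}\subset W$. Van Kampen's theorem now gives $W=\pi_y$.
\end{proof}

\subsection{Enlarging the stabilizer of a curve}\label{subsec:Ha}

\begin{definition}
A pair of curves $(a,b)$ in $\Sigma$ is \emph{elementary} if they cross transversally in exactly two points and a regular neighborhood of $a\cup b$ in $\Sigma^\circ$ is a four-holed sphere with connected complement.
\end{definition}

Both curves of an elementary pair are nonseparating. The complement of the four-holed sphere has genus $g-3$ and carries all the marked points. The four-holed sphere has a rotation that preserves both curves and reverses the orientation of $a$. By change of coordinates, $\Mod_{g,n}$ therefore acts transitively on elementary pairs $(a,b)$ equipped with an orientation of $a$.

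It follows that, for a nonseparating curve $a$, the group
\[
H_a=\langle D_a,T_b\rangle,\qquad (a,b)\text{ elementary},
\]
does not depend on $b$. It satisfies $fH_af^{-1}=H_{f(a)}$.

\begin{lemma}\label{lem:pair}
Let $a$ and $a'$ be disjoint nonseparating curves whose union cuts $\Sigma$ into two pieces of positive genus. Then $H_a=H_{a'}$.
\end{lemma}

\begin{proof}
Let $S$ be the result of cutting $\Sigma$ along $a'$. The curve $a$ separates $S$ into the two given pieces $S_1$ and $S_2$. Choose $b\subset S$ as in Lemma~\ref{lem:generation}. Its two crossings with $a$ have opposite signs, so a regular neighborhood of $a\cup b$ is a four-holed sphere. The complement of this neighborhood in $\Sigma$ is obtained by gluing two connected surfaces along $a'$. Thus $(a,b)$ is elementary.

The images of $\Mod(S_1)$ and $\Mod(S_2)$ lie in $D_a$. So Lemma~\ref{lem:generation} gives $D_{a'}\subset H_a$. On the other hand $T_b\in D_{a'}$. Hence $H_a=\langle D_a,D_{a'}\rangle$, which is symmetric in $a$ and $a'$.
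\end{proof}

\begin{proposition}\label{prop:Ha}
Let $a$ be a nonseparating curve.
\begin{enumerate}
\item For every marked point $x$, we have $[\pi_x,\pi_x]\subset H_a$.
\item If $n=0$, then $[\mI_g,\mI_g]\subset H_a$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Choose an annulus with boundary $a\cup a'$ whose only marked point is $x$. Its complement has genus $g-1\geq2$. So there is a curve $c$ that divides the complement into two pieces of positive genus, one bounded by $a\cup c$ and the other by $a'\cup c$. Lemma~\ref{lem:pair} gives $H_a=H_c=H_{a'}$.

Let $\beta$ be a simple loop at $x$ that crosses each of $a$ and $a'$ once. Pushing $x$ around $\beta$ in one of the two directions takes $a$ to $a'$. Hence $\beta$ normalizes $H_a$. The group $\pi_x$ is generated by $\beta$ and the loops disjoint from $a$, and the latter lie in $D_a\subset H_a$. Thus $H_a\cap\pi_x$ is normal in $\pi_x$ with cyclic quotient.

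(2) Orient $a$, let $v$ be its homology class, and let $\Lambda\supset\mI_g$ be the stabilizer of $v$ in $\Mod_g$. Then $H_a\subset\Lambda$. Let $\mathcal C$ be the set of isotopy classes of oriented curves representing $v$. Two distinct disjoint members of $\mathcal C$ cut $\Sigma$ into two pieces of positive genus. By Lemma~\ref{lem:pair} and Theorem~\ref{thm:putman}, $H_c=H_a$ for all $c\in\mathcal C$. So $H_a$ is normal in $\Lambda$.

Let $c,c'\in\mathcal C$ be distinct and disjoint. Call $c'$ a \emph{successor} of $c$, and $c$ a \emph{predecessor} of $c'$, if the piece lying to the left of $c$ has genus one. By change of coordinates, $D_a$ acts transitively on the successors of $a$, and also on its predecessors. Choose $h\in\Lambda$ taking $a$ to a successor. Then $h^{-1}(a)$ is a predecessor of $a$. So the orbit of $a$ under $\langle D_a,h\rangle$ is closed under taking successors and predecessors.

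Any two distinct disjoint members of $\mathcal C$ are joined by a chain of successors, obtained by dividing a piece between them into pieces of genus one. By Theorem~\ref{thm:putman}, the orbit is therefore all of $\mathcal C$. Since $D_a$ is the full stabilizer of $a$, we get $\Lambda=\langle D_a,h\rangle$. Hence $\Lambda/H_a$ is cyclic, and $[\mI_g,\mI_g]\subset[\Lambda,\Lambda]\subset H_a$.
\end{proof}

\subsection{The pants decomposition}\label{subsec:pants}

Let $X_g$ be the graph obtained from a cycle of length $2g-2$ by joining each pair of opposite vertices by an edge. It is trivalent, has no loops or multiple edges, and has first Betti number $g$. It is also $3$-connected. Indeed, if deleting two vertices breaks the cycle into two arcs, then any vertex of a shortest arc is joined to the other arc.

Replace each vertex of $X_g$ by a pair of pants and glue according to the edges. This gives a closed surface of genus $g$ with a pants decomposition $\{a_e\}$ indexed by the edges. Fix an edge $e_0$. Replace $a_{e_0}$ by parallel curves $c_0,\dots,c_n$, in this order, and put the marked point $x_i$ between $c_{i-1}$ and $c_i$. We obtain a pants decomposition
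\[
P=\{a_e\mid e\neq e_0\}\cup\{c_0,\dots,c_n\}
\]
of $\Sigma_{g,n}$. All of its $3g-3+n$ curves are nonseparating.

Part (2) of the next lemma is a version of the monodromy computation in \cite[Section 4.1]{BF24}.

\begin{lemma}\label{lem:pants}\leavevmode
\begin{enumerate}
\item Let $a\in P$. If $n>0$, assume that $a$ is none of the $c_i$. Then there is a curve $b$, disjoint from all other curves of $P$, such that $(a,b)$ is elementary.
\item If $n=0$, then for every prime $p$ the twists about the curves of $P$ generate a subgroup of $\PSp_{2g}(\F_p)$ isomorphic to $(\Z/p\Z)^{3g-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The two pairs of pants adjacent to $a$ form an embedded four-holed sphere without marked points. Its complement is connected, because $X_g$ has no multiple edges and stays connected when two vertices are deleted. Take for $b$ a curve in this sphere with geometric intersection number $2$ with $a$.

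(2) With a suitable sign convention, the product $u=\prod_fT_{a_f}^{k_f}$ acts on $H_1(\Sigma,\F_p)$ by
\[
u(y)=y+\sum_fk_f\langle y,a_f\rangle\,a_f.
\]
This map is unipotent. So if it is trivial in $\PSp_{2g}(\F_p)$, it is the identity.

Fix an edge $e$. By Menger's theorem, its endpoints are joined by three internally disjoint paths, and at least two of them avoid $e$. Adding $e$ gives two cycles whose only common edge is $e$. Lift them to closed curves $\gamma,\gamma'$ in $\Sigma$, each crossing $a_f$ once if $f$ lies on its cycle and missing $a_f$ otherwise. Then $\langle u(\gamma)-\gamma,\gamma'\rangle=\pm k_e$. Thus $u=1$ if and only if every $k_e$ is divisible by $p$.
\end{proof}

\subsection{Relations along the annulus}\label{subsec:annulus}

Lemma~\ref{lem:pants}(1) says nothing about the curves $c_i$ when $n>0$, so we treat them separately. Let $\rho\colon\Mod_{g,n}\to G$ be a homomorphism to a finite group, and fix an integer $r$. For a nonseparating curve $a$, put
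\[
\tau_a=\rho(T_a^r),\qquad Z_a=\{f\in\Mod_{g,n}\mid\rho(f)\text{ commutes with }\tau_a\}.
\]
Then $D_a\subset Z_a$ and $fZ_af^{-1}=Z_{f(a)}$.

\begin{lemma}\label{lem:annulus}
Let $1\leq i\leq n$ and $x=x_i$. Suppose that $\tau_{c_{i-1}}\in\langle\tau_{c_i},\dots,\tau_{c_n}\rangle$. Then $[\pi_x,\pi_x]\subset Z_a$ for every nonseparating curve $a$.
\end{lemma}

\begin{proof}
Let $a$ be a nonseparating curve and $\beta\in\pi_x$ an oriented simple loop that crosses $a$ once. Cutting $\Sigma$ along $a\cup\beta$ gives a surface $U$ of genus $g-1$ with one boundary component, which carries the marked points other than $x$. The point $x$ appears twice on $\partial U$. Let $q$ be the copy on the left of $\beta$. Let $\delta\in\pi_x$ be the image of a nonseparating simple loop in $U^\circ$ based at $q$. We call such a triple $(a,\beta,\delta)$ a \emph{frame}.

By change of coordinates and Lemma~\ref{lem:loops}, $\Mod_{g,n}$ acts transitively on frames up to inversion of $\delta$. Hence the set
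\[
I=\{s\in\Z\mid\beta^s\delta\beta^{-s}\in Z_a\}
\]
is the same for all frames. It contains $0$, since $\delta$ is disjoint from $a$. It is invariant under translation by $|G|$.

\smallskip
\emph{Step 1: $I=\Z$.} Let $R$ be the annulus bounded by $c_0$ and $c_n$ that contains the marked points. Choose a simple loop $\beta$ at $x$ that first crosses $c_i,\dots,c_n$, then runs outside $R$, and finally crosses $c_0,\dots,c_{i-1}$, meeting each of these curves once. Split it as $\beta=\beta_1\beta_2$ at a point $y$ outside $R$.

Cutting the closure of $\Sigma\setminus R$ along $\beta$ gives a surface of genus $g-1$. Choose in it a nonseparating simple loop $d$ based at the left copy of $y$. Put
\[
\delta_1=\beta_1d\beta_1^{-1},\qquad\delta_2=\beta_2^{-1}d\beta_2,
\qquad\text{so that}\qquad\delta_1=\beta\delta_2\beta^{-1}.
\]
The path $\beta_1$ misses $c_{i-1}$. After cutting $\Sigma$ along $c_{i-1}\cup\beta$, we can therefore slide the base point of $d$ to $q$ along the left copy of $\beta_1$. This shows that $(c_{i-1},\beta,\delta_1)$ is a frame. Likewise $\beta_2$ misses $c_j$ for $j\geq i$, so $(c_j,\beta,\delta_2)$ is a frame for these $j$.

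Let $s\in I$. Then $\beta^s\delta_2\beta^{-s}$ lies in $Z_{c_j}$ for all $j\geq i$. By hypothesis it also lies in $Z_{c_{i-1}}$. Since it equals $\beta^{s-1}\delta_1\beta^{1-s}$, we get $s-1\in I$. So $I$ contains all nonpositive integers, and $I=\Z$ by periodicity.

\smallskip
\emph{Step 2.} Return to an arbitrary pair $(a,\beta)$ with cut surface $U$. Let $W\subset\pi_x$ be generated by the conjugates of the image of $\pi_1(U^\circ,q)$ under all powers of $\beta$. By Step 1 and Lemma~\ref{lem:loops}, $W\subset Z_a$.

Split $\beta=\beta'\beta''$ at its crossing with $a$. Orient $a$ so that it leaves $\beta$ to the left, and put $\alpha=\beta'a\beta'^{-1}$. This loop can be homotoped off $a$, so $\alpha\in Z_a$. The group $\pi_x$ is generated by $W$, $\alpha$, and $\beta$. The boundary loop of $U$ at $q$ is
\[
\beta'a\beta'^{-1}\beta''^{-1}a^{-1}\beta''=\alpha\beta^{-1}\alpha^{-1}\beta.
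\]
This element and its conjugate $\beta\alpha\beta^{-1}\alpha^{-1}$ lie in $W$. Hence $\beta$ normalizes $\langle W,\alpha\rangle$. So $\langle W,\alpha\rangle$ is normal in $\pi_x$ with cyclic quotient, and $[\pi_x,\pi_x]\subset\langle W,\alpha\rangle\subset Z_a$.
\end{proof}

\subsection{Independence of the twists}

\begin{proposition}\label{prop:independence}
Let $g\geq3$, and let $\rho\colon\Mod_{g,n}\to G$ be a surjection onto a monolithic finite group. Assume that $\rho(\pi_x)\neq1$ for every marked point $x$. Let $m$ be the order in $G$ of a nonseparating twist, and let $p\mid m$ be a prime. For the decomposition $P$ of Subsection~\ref{subsec:pants}, the elements
\[
\tau_a=\rho(T_a^{m/p}),\qquad a\in P,
\]
generate a group isomorphic to $(\Z/p\Z)^{3g-3+n}$.
\end{proposition}

\begin{proof}
We use the groups $Z_a$ of Subsection~\ref{subsec:annulus}, with $r=m/p$. We begin with an observation.
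\begin{itemize}
\item[($*$)] If $L$ is a normal subgroup of $\Mod_{g,n}$ and $[L,L]\subset Z_a$ for some nonseparating curve $a$, then $\rho(L)=1$.
\end{itemize}
Let $M$ be the unique minimal normal subgroup of $G$. It is nonabelian, so $[M,M]=M$. The elements $\tau_c$, for all nonseparating curves $c$, generate a nontrivial normal subgroup of $G$, which must contain $M$. Since $[L,L]$ is normal, it lies in every $Z_c$. Hence $\rho([L,L])$ centralizes $M$. If $\rho(L)\neq1$, then $\rho(L)\supset M$ and so $\rho([L,L])\supset M$. This would make $M$ abelian, which proves ($*$).

The elements $\tau_a$, $a\in P$, commute and have order $p$. Suppose that
\[
\prod_{a\in P}\tau_a^{k_a}=1,\qquad k_a\in\F_p\text{ not all zero}.
\]

\emph{Case 1: $k_a\neq0$ for a curve $a$ to which Lemma~\ref{lem:pants}(1) applies.} This always holds if $n=0$. The element $\tau_a$ is a product of powers of the $\tau_c$ with $c\in P\setminus\{a\}$. The curve $b$ of that lemma is disjoint from all these $c$, so $T_b\in Z_a$. Hence $H_a\subset Z_a$.

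If $n>0$, then Proposition~\ref{prop:Ha}(1) and ($*$) give $\rho(\pi_{x_1})=1$, contrary to assumption. If $n=0$, then Proposition~\ref{prop:Ha}(2) and ($*$) give $\rho(\mI_g)=1$. By Corollary~\ref{cor:sp}, $\rho$ is the standard map onto $\PSp_{2g}(\F_\ell)$ for some prime $\ell$. A twist has order $\ell$ in this group, so $m=\ell=p$ and $\tau_c=\rho(T_c)$ for all $c\in P$. The relation now contradicts Lemma~\ref{lem:pants}(2).

\emph{Case 2: $n>0$ and the relation involves only $c_0,\dots,c_n$.} At least two exponents are nonzero, since each $\tau_a$ has order $p$. So the first curve with a nonzero exponent is $c_{i-1}$ for some $1\leq i\leq n$, and $\tau_{c_{i-1}}\in\langle\tau_{c_i},\dots,\tau_{c_n}\rangle$. Lemma~\ref{lem:annulus} and ($*$) give $\rho(\pi_{x_i})=1$, again a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of parts (1) and (2)]
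The homomorphism $\rho$ kills $\pi_x$ for every inactive point $x$. So it factors through the group $\Mod_{g,k}$ obtained by forgetting these points, and all $k$ remaining points are active for the induced homomorphism. The cover is therefore pulled back from $\mM_{g,k}$, which gives
\[
\ed(M_\Gamma\to M_{g,n})\leq3g-3+k.
\]

Suppose first that $G$ is monolithic. Then $\Rad(G)=1$, so $m$ is the order of a nonseparating twist in $G$. Let $p\mid m$, and apply Proposition~\ref{prop:independence} to $\Mod_{g,k}\to G$. Choose the curves of the resulting decomposition of $\Sigma_{g,k}$ to avoid the inactive points, and extend them to a pants decomposition $P'$ of $\Sigma_{g,n}$. Forgetting points takes each twist to the twist about the same curve. Hence
\begin{equation}\label{eq:rank}
\rank_pA_{P'}\geq3g-3+k.
\end{equation}
Theorem~\ref{thm:fixed} now proves (2).

Let $G$ be arbitrary. It is nontrivial and perfect, so $\overline G=G/\Rad(G)$ is nontrivial. Since nonseparating twists generate $\overline G$, we have $m>1$.

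The minimal normal subgroups $M_1,\dots,M_s$ of $\overline G$ are nonabelian and hence have trivial center. The intersection of their centralizers is a normal subgroup containing no $M_j$, so it is trivial. Thus $\overline G$ embeds in $\prod_jG_j$, where $G_j$ is the image of $\overline G$ in $\Aut(M_j)$. In $G_j$, the inner automorphisms form a nonabelian minimal normal subgroup with trivial centralizer. Any other minimal normal subgroup would centralize it. So $G_j$ is monolithic.

A prime $p\mid m$ divides the order of a nonseparating twist in some $G_j$. Apply \eqref{eq:rank} to the surjection $\Mod_{g,n}\to G_j$. We obtain a pants decomposition $P'$ such that the image of $A_{P'}$ in $G_j$ has $p$-rank at least $3g-3$. Then $\rank_pA_{P'}\geq3g-3$, and Theorem~\ref{thm:fixed} proves (1).
\end{proof}

\begin{proof}[Proof of part (3)]
If $G$ is cyclic, the extension of function fields is nontrivial and is generated by a single radical. Its essential dimension is therefore $1$.

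Now suppose that the cover is not $p$-incompressible for any prime $p$. We show that $G$ is cyclic. The group $\Mod_2$ is generated by the twists about a chain of five curves $a_1,\dots,a_5$, in which consecutive curves meet once and the others are disjoint \cite[Section 4.4]{FM12}. Put $\sigma_i=\rho(T_{a_i})$. The curves $a_1,a_3,a_5$ form a pants decomposition, and every permutation of them is induced by a mapping class. So the lattice
\[
J=\{(u_1,u_3,u_5)\in\Z^3\mid\sigma_1^{u_1}\sigma_3^{u_3}\sigma_5^{u_5}=1\}
\]
is invariant under permutations of the coordinates. By Theorem~\ref{thm:fixed}, $J$ is not contained in $p\Z^3$ for any $p$. By symmetry, its first projection is then all of $\Z$. Choose $(1,u,v)\in J$.

Subtracting $(1,u,v)$ from $(u,1,v)$ and permuting coordinates, we find
\[
\sigma_1^{u-1}=\sigma_3^{u-1}=\sigma_5^{u-1}.
\]
Each generator commutes with $\sigma_1$ or with $\sigma_5$, so this element is central. The same holds with $v$ in place of $u$. Consequently $\sigma_1\sigma_3\sigma_5=1$ in $G/Z(G)$.

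We now work in $G/Z(G)$. The element $z=\sigma_5^{-1}$ commutes with $\sigma_1$ and $\sigma_2$, and $\sigma_3=z\sigma_1^{-1}$. The braid relation $\sigma_2\sigma_3\sigma_2=\sigma_3\sigma_2\sigma_3$ becomes
\[
\sigma_2\sigma_1^{-1}\sigma_2=z\,\sigma_1^{-1}\sigma_2\sigma_1^{-1}.
\]
So $\sigma_5\in\langle\sigma_1,\sigma_2\rangle$, and hence $\sigma_5$ commutes with $\sigma_4$. Commuting elements that satisfy the braid relation are equal. Thus $\sigma_5=\sigma_4$, and repeating the argument gives $\sigma_4=\sigma_3=\sigma_2=\sigma_1$. Therefore $G/Z(G)$ is cyclic and $G$ is abelian. As $G$ is generated by conjugate elements, it is cyclic.
\end{proof}

\section{Examples of lower bounds}\label{sec:examples}

Throughout this section $g\geq3$, and $\pi=\pi_1(\Sigma_g)$ has standard generators $\alpha_1,\beta_1,\dots,\alpha_g,\beta_g$.

\subsection{Unramified covers of a general curve}\label{subsec:ex1}

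Let $\phi\colon\pi\to H$ be a surjection onto a finite group, and let $\Gamma\subset\Mod_g$ be the stabilizer of $\ker\phi$. The variety $M_\Gamma$ parametrizes curves of genus $g$ with an unramified Galois cover of the given topological type. By Theorem~\ref{thm:main}(1), there are only two possibilities. Either $\ker\phi$ is invariant under $\Mod_g$, so that the curve determines its cover, or $\ed(M_\Gamma\to M_g)=3g-3$.

To name a prime, suppose that $\phi(\alpha_2),\dots,\phi(\alpha_g)$ generate $H$ and that $\phi(\alpha_1)$ has order divisible by $p$. The twist $T$ about $\alpha_1$ multiplies $\beta_1$ by $\alpha_1^{\pm1}$ and fixes the other generators. If $T^j$ preserves $\ker\phi$, the induced automorphism of $H$ fixes a generating set, so $\phi(\alpha_1)^j=1$. Hence $p$ divides the order of $\rho(T)$.

If $H$ is nonabelian simple and $g$ is large in terms of $H$, then $G$ is the full alternating group on the orbit of $\ker\phi$, by Dunfield and Thurston \cite[Theorem 7.4]{DT06}. In this case $M_\Gamma\to M_g$ is $p$-incompressible.

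\subsection{A point on an unramified cover}\label{subsec:ex2}

Let $\phi\colon\pi\to H$ be a surjection onto a nonabelian finite simple group, with no further assumption on $g$. The group $\Mod_{g,1}$ acts on $\pi=\pi_{x_1}$. Let $\Gamma$ be the stabilizer of $\phi$. Then $M_\Gamma$ parametrizes unramified $H$-covers of the given type together with a point on the covering curve.

Let $\pi'$ be the intersection of the kernels of the homomorphisms in the orbit of $\phi$. Then $\pi/\pi'\cong H^j$, where $j$ is the number of distinct kernels, and $G$ is the image of $\Mod_{g,1}$ in $\Aut(H^j)$. This image permutes the factors transitively. It contains the inner automorphisms, which form the image of $\pi_{x_1}$. So $G$ is monolithic and $k=1$. Theorem~\ref{thm:main}(2) gives
\[
\ed(M_\Gamma\to M_{g,1})=3g-2.
\]

\subsection{Roots of line bundles}\label{subsec:ex3}

Take $n=2g-2$ and a prime $p$. Consider the cover of $\mM_{g,n}$ whose fiber over $(C,x_1,\dots,x_n)$ is the set of $p$-th roots, in the Jacobian of $C$, of
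\[
\omega_C(-x_1-\dots-x_n).
\]
Each group $\pi_{x_i}$ acts on the fiber by translations, through its surjection onto $H_1(C,\F_p)$. So the cover is connected and every marked point is active.

On the other hand, the cover is pulled back from multiplication by $p$ on the universal Jacobian, which has dimension $4g-3$. Its essential dimension is thus at most $4g-3$, which is less than $3g-3+k=5g-5$. The hypothesis on $G$ in Theorem~\ref{thm:main}(2) therefore cannot be omitted.

\begin{thebibliography}{FKW21}
\addcontentsline{toc}{section}{References}

\bibitem[ACG11]{ACG11} Enrico Arbarello, Maurizio Cornalba, and Phillip A. Griffiths. \emph{Geometry of Algebraic Curves, Volume II}. Springer, 2011.

\bibitem[BMS67]{BMS67} Hyman Bass, John Milnor, and Jean-Pierre Serre. \emph{Solution of the congruence subgroup problem for $SL_n$ $(n\geq3)$ and $Sp_{2n}$ $(n\geq2)$}. Publ. Math. IH\'ES 33 (1967).

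\bibitem[BF24]{BF24} Patrick Brosnan and Najmuddin Fakhruddin. \emph{Fixed points, local monodromy, and incompressibility of congruence covers}. J. Algebraic Geom. 33 (2024). arXiv:2007.01752.

\bibitem[BR97]{BR97} Joe Buhler and Zinovy Reichstein. \emph{On the essential dimension of a finite group}. Compositio Math. 106 (1997).

\bibitem[DT06]{DT06} Nathan M. Dunfield and William P. Thurston. \emph{Finite covers of random 3-manifolds}. Invent. Math. 166 (2006).

\bibitem[EP05]{EP05} Antonio J. Engler and Alexander Prestel. \emph{Valued Fields}. Springer, 2005.

\bibitem[FKW21]{FKW21} Benson Farb, Mark Kisin, and Jesse Wolfson. \emph{The essential dimension of congruence covers}. Compositio Math. 157 (2021). arXiv:1901.09013.

\bibitem[FM12]{FM12} Benson Farb and Dan Margalit. \emph{A Primer on Mapping Class Groups}. Princeton University Press, 2012.

\bibitem[Fun13]{Fun13} Louis Funar. \emph{Zariski density and finite quotients of mapping class groups}. Int. Math. Res. Not. (2013).

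\bibitem[HM12]{HM12} Allen Hatcher and Dan Margalit. \emph{Generating the Torelli group}. Enseign. Math. 58 (2012). arXiv:1110.0876.

\bibitem[KP20]{KP20} Dawid Kielak and Emilio Pierro. \emph{On the smallest non-trivial quotients of mapping class groups}. Groups Geom. Dyn. 14 (2020). arXiv:1705.10223.

\bibitem[MR12]{MR12} Gregor Masbaum and Alan W. Reid. \emph{All finite groups are involved in the mapping class group}. Geom. Topol. 16 (2012).

\bibitem[Men65]{Men65} Jens Mennicke. \emph{Zur Theorie der Siegelschen Modulgruppe}. Math. Ann. 159 (1965).

\bibitem[Put08]{Put08} Andrew Putman. \emph{A note on the connectivity of certain complexes associated to surfaces}. Enseign. Math. 54 (2008). arXiv:math/0612762.

\bibitem[RY00]{RY00} Zinovy Reichstein and Boris Youssin. \emph{Essential dimensions of algebraic groups and a resolution theorem for $G$-varieties}. With an appendix by J\'anos Koll\'ar and Endre Szab\'o. Canad. J. Math. 52 (2000).

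\end{thebibliography}

\end{document}
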